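\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Z{{\bf Z}}
\def\ii{{\rm i}}
\def\cX{{\mathcal X}}
\def\cP{{\mathcal P}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cA{{\mathcal A}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\Sp{{\rm Sp}}
\def\Sym{{\rm Sym}}
\def\<{\langle}
\def\>{\rangle}
\def\hb{\hfill\vrule height0.18cm width0.14cm\medskip}
\def\head#1{\medskip\noindent{\bf #1}\ }

\title{Integral invariants of the charged and classical $n$-body problems:\\
proof of a conjecture of Poincar\'e}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Poincar\'e conjectured in 1899 that the three-body problem has no algebraic integral invariants besides the
known ones. We prove this for all $n\ge3$ and all positive masses, in the plane and in space. More generally, we
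determine all real analytic or real meromorphic tensor fields preserved by the flow, with or without dependence
on time. They are generated by the classical first integrals, their differentials, the symplectic form and
Poincar\'e's scaling invariant. The proof uses the equations of motion in the pulsating coordinates of an elliptic
relative equilibrium, continued to complex values of the eccentricity. It also applies to charged bodies.
\end{abstract}

\section{Main results}

Let $n\ge3$ particles with masses $m_i>0$ and charges $e_i\in\R$ move in $\R^d$, where $d=2$ or $3$. We fix the
center of mass, and give the space
$$ \cX=\Big\{q\in(\R^d)^n\ \Big|\ \sum_i m_iq_i=0\Big\},\qquad N=\dim\cX=d(n-1), $$
the inner product $\<q,q'\>=\sum_i m_i\,q_i\cdot q_i'$. Gradients and the norm $\|\cdot\|$ refer to this product,
and $q_{ij}$ stands for $q_i-q_j$. The equations of motion are
\begin{equation}\label{1.1}
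\dot q=p,\quad \dot p=\nabla U(q),\qquad
U(q)=\sum_{i<j}\frac{\kappa_{ij}}{|q_{ij}|},\quad \kappa_{ij}=m_im_j-e_ie_j .
\end{equation}
The phase space $\cP$ consists of the $(q,p)\in\cX^2$ with $q_{ij}\ne0$ for all $i\neq j$. It is connected.
For a function $f$ put $X_f=(\nabla_pf,-\nabla_qf)$ and $\{f,g\}=X_fg$. Then (\ref{1.1}) is the vector field $X_H$ of
$H=\frac12\|p\|^2-U(q)$. We denote by $C_1,\dots,C_\nu$, with $\nu=d(d-1)/2$, the components of the angular momentum.

A function is {\it real meromorphic} if it is locally a quotient of complex valued real analytic functions. Let
$\cO\subset\cP$ be open. An {\it invariant} on $\cO$ is a covariant tensor field $T=T_t(x)$ on $\cO$, of any
order $l\ge0$ and possibly depending on the time, whose components are real meromorphic on $\R\times\cO$ and
which satisfies
\begin{equation}\label{1.2} \partial_tT+L_{X_H}T=0 . \end{equation}
Equivalently, $T(\xi_1,\dots,\xi_l)$ is constant whenever $\xi_1,\dots,\xi_l$ solve the linearized system along
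a solution of (\ref{1.1}). Alternating invariants give Poincar\'e's integral invariants $\int T$, and symmetric
ones give his invariants $\int T(dx,\dots,dx)^{1/l}$. Contravariant indices need no separate treatment, since
they can be lowered by the symplectic form.

The known invariants are $H$, the $C_a$, their differentials, and
\begin{equation}\label{1.3}
\omega=\sum_i m_i\,dp_i\wedge dq_i,\qquad \vartheta=\eta-3t\,dH,\qquad\mbox{where }\ \eta=\<p,dq\>+2\<q,dp\>.
\end{equation}
The form $\vartheta$ comes from the scaling field $Z=(2q,-p)$. Indeed
\begin{equation}\label{1.4}
\iota_{X_f}\omega=-df,\qquad \iota_Z\omega=-\eta,\qquad d\eta=-\omega,\qquad \eta(X_H)=-ZH=2H,
\end{equation}
so that $L_{X_H}\eta=3\,dH$.

Poincar\'e formed these invariants in Chapter XXIII of \cite{Po} (1899). He asked whether the three-body
problem has other algebraic integral invariants, and conjectured that it has none. Kozlov (\cite{Ko1}, 1995)
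treated the conjecture for the restricted three-body problem in a perturbative setting; see also his survey
\cite{Ko2}. We know of no earlier proof for the unrestricted problem.

Much more is known about first integrals. Bruns (\cite{Br}, 1887) showed that the algebraic ones are the
classical ones, and Julliard-Tosel (\cite{JT}, 2000) completed and extended his proof. For the planar three-body
problem, Tsygvintsev (\cite{Ts}, 2001) excluded a complete set of complex meromorphic integrals, and Morales-Ruiz
and Simon (\cite{MoS}, 2009) excluded a single additional one. Combot \cite{Co2} proved that the planar $n$-body
problem is not meromorphically integrable for any positive masses. Maciejewski, Przybylska and Combot
(\cite{MPC}, 2025) proved that it is not rationally integrable on any level $(H,C_1)\neq(0,0)$. Results of this
kind do not decide Poincar\'e's question. For example, the geodesic flow on the unit tangent bundle of a closed
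hyperbolic surface has no nonconstant analytic integral, but it preserves an analytic Lorentz metric.

Our starting point is the paper \cite{ZL} of Zhou and Long. Using the coordinates of Meyer and Schmidt \cite{MS},
they showed that charges do not change the form of the equations along an elliptic relative equilibrium. The
interaction enters through the potential near a central configuration, and the Kepler motion enters only through
the factor $1/(1+e\cos\theta)$. They used the linear part of these equations to transfer stability results from
the classical to the charged three-body problem. We keep the nonlinear terms and let $e$ and $\theta$ be complex.
The positions of the singularities are then the same for all masses and charges, and their monodromy determines
the invariants.

We assume throughout that
\begin{equation}\label{1.5}
\kappa_{ij}\neq0\ \mbox{ for all }i\ne j,\quad\mbox{and}\quad
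\nabla U(a)=-a\ \mbox{ for some planar configuration }a\in\cX .
\end{equation}
If all $\kappa_{ij}>0$, we may take for $a$ a minimum point of $\frac12\|q\|^2+U(q)$ among planar configurations.
Hence {\it (\ref{1.5}) holds in the Newtonian problem for all positive masses}. It also holds for the classical
helium atom, with the nucleus midway between the electrons.

A {\it classical function} is a real meromorphic function $f$, independent of $t$, such that
$df\wedge dH\wedge dC_1\wedge\dots\wedge dC_\nu=0$. A {\it monomial} in some given tensors is a tensor product of
copies of them, with the arguments permuted in any way. The empty product is $1$.

\head{Theorem 1.1}{\it Let $n\ge3$ and $d\in\{2,3\}$, and assume (\ref{1.5}).

(i) The invariants on $\cP$ are exactly the linear combinations of monomials in
$$ \omega,\quad dH,\quad dC_1,\ \dots,\ dC_\nu,\quad \vartheta $$
whose coefficients are classical functions.

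(ii) The invariants which do not depend on $t$ are exactly the linear combinations of monomials in
$\omega$, $dH$, $dC_1,\dots,dC_\nu$ and $\eta\wedge dH$ whose coefficients are classical functions.}

\medskip
Poincar\'e's conjecture concerns algebraic components, which may be multivalued. It is the Newtonian case $n=3$ of
the next theorem.

\head{Theorem 1.2}{\it Under the same assumptions, let $T$ be a local solution of (\ref{1.2}) whose components are
algebraic functions of $(t,q,p)$. Then $T$ is a linear combination of the monomials in Theorem 1.1(i), and the
coefficients can be chosen to be algebraic functions of $H,C_1,\dots,C_\nu$.}

\medskip
Theorem 1.1 also determines the infinitesimal symmetries and the Hamiltonian structures of (\ref{1.1}).

\head{Corollary 1.3}{\it Under the same assumptions, the following holds for real meromorphic tensor fields on $\cP$.

(i) A vector field commuting with $X_H$ is a linear combination of $X_H,X_{C_1},\dots,X_{C_\nu}$ whose
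coefficients are classical functions.

(ii) The flow preserves no Riemannian or pseudo-Riemannian metric.

(iii) Near a generic point, a closed $2$-form preserved by the flow equals $-d(f(H)\eta)+\beta$, where $\beta$ is
a closed $2$-form in the variables $H,C_1,\dots,C_\nu$.}

\medskip
{\bf Proof.} Part (i) is Theorem 1.1(ii) for $l=1$. By the case $l=2$, a symmetric invariant has rank at most
$\nu+1<2N$, which gives (ii). An alternating one is locally $f\omega+g\,\eta\wedge dH+\beta$, where $f$, $g$ and
$\beta$ involve only $H$ and the $C_a$. Its differential is
$$ (df-g\,dH)\wedge\omega+dg\wedge\eta\wedge dH+d\beta . $$
The common kernel of $dH$, the $dC_a$ and $\eta$ has dimension at least $2N-\nu-2>N$. So it contains vectors
$\xi,\xi'$ with $\omega(\xi,\xi')\ne0$. Inserting them gives $df=g\,dH$. Thus $f=f(H)$ and $g=f'(H)$, and (iii)
follows. \hb

Fixing the center of mass loses nothing. If it has position $Q$ and velocity $P$, take $Q-tP$ and $P$ as
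coordinates. The components of an invariant with respect to their differentials are invariants of (\ref{1.1})
depending on parameters, and the theorems apply for generic values of these. So one only has to add $Q-tP$, $P$
and their differentials to the list in Theorem 1.1(i). We do not treat tensors defined only on one level of $H$
and the $C_a$. In particular, the theorem of \cite{MPC} does not follow from ours.

Section 2 shows that a real invariant is preserved by all commutators of the complex monodromy along an elliptic
relative equilibrium. Section 3 computes two monodromy maps and derives from them a Lie algebra of vector fields
preserving every invariant. Section 4 determines the jets of this Lie algebra and proves Theorems 1.1 and 1.2.
The Appendix contains a lemma from invariant theory.

\section{Central configurations and the monodromy of the homographic solutions}

Monodromy along a complex solution was introduced as an obstruction to first integrals by Ziglin \cite{Zi1},
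who later applied it to real analytic integrals as well \cite{Zi2}. Here we pass from the real to the complex
domain by varying the eccentricity.

As in \cite{Co1}, we treat the mutual distances as variables. Extend the inner products bilinearly to complex
vectors. Let $\cP_\C$ be the manifold of all $(q,p,(r_{ij}))$ with $q,p\in\cX\otimes\C$ and
$r_{ij}^2=q_{ij}\cdot q_{ij}\neq0$. The field $X_H$ is holomorphic on $\cP_\C$, and $\cP$ is the subset on which
$q,p$ are real and all $r_{ij}>0$.

Let $a$ be the central configuration in (\ref{1.5}), and let $J$ be the rotation by $\pi/2$ in its plane. For
$k\in\C\setminus\{\pm\ii\}$ and $\zeta=\exp(\ii E)$ put
\begin{equation}\label{2.1}
e=\frac{2k}{1+k^2},\qquad c=\frac{1-k^2}{1+k^2},\qquad
r=1-e\cos E=\frac{(\zeta-k)(1-k\zeta)}{(1+k^2)\zeta}.
\end{equation}
Let $\Sigma_k=\{\zeta\ne0\mid r\neq0\}$, so that $\Sigma_k=\C\setminus\{0,k,1/k\}$ if $k\ne0$. For
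$\zeta\in\Sigma_k$ define $x(k,\zeta)\in\cP_\C$ by
\begin{equation}\label{2.2}
q=(\cos E-e)\,a+c\sin E\,Ja,\qquad p=\frac{-\sin E\,a+c\cos E\,Ja}{r},\qquad r_{ij}=r\,|a_{ij}| .
\end{equation}
At this point $\nabla U=-q/r^3$. Hence, by Kepler's formulas, $x(k,\cdot)$ solves (\ref{1.1}) when the time is
given by $dt=r\,dE$. Put
$$ \mathcal R=\{(k,\zeta)\mid k\in\R,\ \zeta\in\Sigma_k,\ |\zeta|=1\},\qquad \cE=x(\mathcal R)\subset\cP . $$
The set $\cE$ consists of elliptic relative equilibria of period $2\pi$ and, for $k=\pm1$, of two homothetic
orbits without their instants of collision.

\head{Definition 2.1}{\it Let $g$ be a loop in $\Sigma_k$ based at $\zeta$. Its monodromy $\Phi_{k,g}$ is the germ
at $x(k,\zeta)$ of the flow of $X_H$, continued along the path described by $t=\int r\,dE$ as one runs through $g$.
The end point of this path is denoted by $\tau(g)$.}

\medskip
The germ $\Phi_{k,g}$ is biholomorphic, fixes $x(k,\zeta)$, and depends only on the homotopy class of $g$. We
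compose loops from left to right, so $\Phi_{k,gg'}=\Phi_{k,g'}\circ\Phi_{k,g}$. Since $\int r\,dE=E-e\sin E$, the
number $\tau(g)$ is $2\pi$ times the winding number of $g$ about $0$. It is real and does not depend on $k$.

\head{Lemma 2.2}{\it Let $A$ and $B$ be real meromorphic tensor fields on a neighborhood of $\cE$ in $\cP$. Then
$\mathcal R$ has a neighborhood $\cN$ in $\C^2$ with the following property. Let $g_s$ be loops in $\Sigma_{k_s}$
based at $\zeta_s$, where $(k_s,g_s)$ depends continuously on $s$ in an interval and $(k_s,\zeta_s)\in\cN$. Then
$\Phi_{k_s,g_s}^*A=B$ holds either for all $s$ or for none.}

\medskip
{\bf Proof.} Extend $A$ and $B$ meromorphically to a neighborhood $\Omega$ of $\cE$ in $\cP_\C$, and let
$\cN=x^{-1}(\Omega)$. Fix $s_0$. Represent $\Phi_{k_{s_0},g_{s_0}}$ by a map $\Phi$ from a small connected
neighborhood $\Omega_0\subset\Omega$ of $x(k_{s_0},\zeta_{s_0})$ into $\Omega$. The solutions starting in
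$\Omega_0$ are holomorphic on discs of a fixed radius about the points of the time path of $g_{s_0}$. For $s$ near
$s_0$, the time path of $g_s$ is uniformly close to that of $g_{s_0}$ and has the same end points. So
$\Phi_{k_s,g_s}$ is the germ of the same map $\Phi$ at $x(k_s,\zeta_s)$. By the identity theorem on $\Omega_0$,
the validity of the equation is locally constant in $s$. \hb

Let $T$ be an invariant on an open set $\cO\supset\cE$, and let $\phi_s$ be the real flow. In the local
coordinates $(t,\phi_{t_0-t}(x))$, equation (\ref{1.2}) says that the components of $T$ do not depend on $t$.
Therefore each $T_t$ is a well defined real meromorphic tensor field on $\cO$, and
\begin{equation}\label{2.3} \phi_s^*T_{t+s}=T_t \end{equation}
near every point whose orbit stays in $\cO$ up to time $s$.

\head{Theorem 2.3}{\it Let $T$ be an invariant on an open set containing $\cE$, and let $0<k<1$. If $g$ lies in
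the commutator subgroup of $\pi_1(\Sigma_k,1)$, then $\Phi_{k,g}^*T_t=T_t$ for all $t\in\R$.}

\medskip
{\bf Proof.} By (\ref{2.3}) we may move the base point along the unit circle to $\ii$. The group
$\Pi=\pi_1(\Sigma_k,\ii)$ is freely generated by loops $g_*,g_1,g_2$ which reach $0,k,1/k$, respectively, through
the upper half plane and turn once counterclockwise. We use these generators to identify the groups for all
$k\in(0,1)$. The unit circle is $\gamma=g_*g_1$.

Let $\Gamma$ be the set of $g\in\Pi$ such that
\begin{equation}\label{2.4} \Phi_{k,g}^*T_{t+\tau(g)}=T_t \end{equation}
for all $t\in\R$ and {\it all} invariants $T$ on neighborhoods of $\cE$. It is a subgroup, and $\gamma\in\Gamma$
by (\ref{2.3}). By Lemma 2.2, condition (\ref{2.4}) does not depend on $k\in(0,1)$. So when we check it for given
$g$, $T$ and $t$, we may take $k$ as close to $1$ or to $0$ as we wish. Since $\tau$ vanishes on commutators, it
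suffices to prove $[\Pi,\Pi]\subset\Gamma$.

\smallskip
{\it Step 1. Turning around $k=1$.} Let $k=\exp(-\delta)$ with $\delta>0$ small, and put
$k_s=\exp(-\delta\exp(\ii\pi s))$ for $s\in\R$. Let $h_s$ be the flow on $\C$ which, in the coordinate
$\log\zeta$ near $\zeta=1$, rotates each circle about the origin, by the angle $\pi s$ if its radius is at most
$2\delta$ and by the angle $0$ if its radius is at least $3\delta$. Then $h_s(\Sigma_k)=\Sigma_{k_s}$ and
$h_s(\ii)=\ii$. As $\delta\to0$, the points $(k_s,\ii)$ tend uniformly to $(1,\ii)\in\mathcal R$.

For $j\in\Z$ the number $k_j=k^{\pm1}$ is real, so (\ref{2.4}) holds for the unit circle in $\Sigma_{k_j}$.
Lemma 2.2, applied to the loops $h_{s-j}(\gamma)$ in $\Sigma_{k_s}$, gives $h_{-j}(\gamma)\in\Gamma$. The map
$h_{-1}$ is the half twist which carries $k$ to $1/k$ through the upper half plane. It induces the Artin
automorphism
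$$ \sigma:\quad g_*\mapsto g_*,\qquad g_1\mapsto g_2,\qquad g_2\mapsto g_2^{-1}g_1g_2 . $$
Put $g_{j+1}=\sigma^j(g_1)$ for all $j\in\Z$. We have shown that $g_*g_j\in\Gamma$ for all $j$. Hence $\Gamma$
contains the group $\Gamma_1$ generated by all $g_i^{-1}g_j$.

Since $\sigma$ fixes $g_1g_2$, we have $g_{j-1}g_j=g_jg_{j+1}$, that is, $g_j^{-1}g_{j-1}=g_{j+1}g_j^{-1}$. So
$\Gamma_1$ is also generated by all $g_ig_j^{-1}$. As $g_1(g_1^{-1}g_j)g_1^{-1}=g_jg_1^{-1}$, the element $g_1$
normalizes $\Gamma_1$. Together with $g_1^{-1}g_2\in\Gamma_1$ this gives
\begin{equation}\label{2.5}
g_1^m(g_1^{-1}g_2)g_1^{-m}\in\Gamma,\qquad g_1^mg_2^{-m}\in\Gamma\qquad\mbox{for all }m\in\Z .
\end{equation}

{\it Step 2. Turning around $k=0$.} Let $0<k<1/4$ be small, and put $k_s=k\exp(\ii\pi s)$ for $0\le s\le1$.
Choose a continuous function $\varphi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$, and now let
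$$ h_s(\zeta)=\zeta\exp\big(\ii\pi s(2\varphi(|\zeta|)-1)\big). $$
Again $h_s(\Sigma_k)=\Sigma_{k_s}$, and the points $(k_s,h_s(\ii))$ are close to the compact subset
$\{0\}\times\{|\zeta|=1\}$ of $\mathcal R$. Moreover $h_1=-\sigma'$, where
$\sigma'(\zeta)=\zeta\exp(2\pi\ii\varphi(|\zeta|))$. This Dehn twist acts by
$\sigma'(g_1)=\gamma g_1\gamma^{-1}$ and $\sigma'(g_2)=g_2$.

Let $g\in\Gamma$. By Lemma 2.2, (\ref{2.4}) holds for the loop $-\sigma'(g)$ in $\Sigma_{-k}$. The symmetry
$(q,p)\mapsto(-q,-p)$ of (\ref{1.1}) sends $x(k,\zeta)$ to $x(-k,-\zeta)$. It therefore preserves $\cE$ and
permutes the invariants defined near $\cE$. Hence $\sigma'(g)\in\Gamma$. Taking $g=g_1^mg_2^{-m}$, we get
\begin{equation}\label{2.6}
g_1^m\gamma^{-1}g_1^{-m}=\gamma^{-1}\,\sigma'(g)\,g^{-1}\in\Gamma\qquad\mbox{for all }m\in\Z .
\end{equation}

The group $\Pi$ is generated by $g_1$, $\gamma$ and $g_1^{-1}g_2$. So the conjugates of the last two elements by
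the powers of $g_1$ generate a normal subgroup with cyclic quotient. This subgroup contains $[\Pi,\Pi]$, and it
lies in $\Gamma$ by (\ref{2.5}) and (\ref{2.6}). \hb

\section{The monodromy at infinity in pulsating coordinates}

Let $0<k<1$. The true anomaly $\theta$ is given by $\exp(\ii\theta)=(\zeta-k)/(1-k\zeta)$. The map
$\theta\mapsto\zeta$ sends $\{\theta\in\C\mid1+e\cos\theta\neq0\}$ onto $\Sigma_k$ and sends $0$ to $1$. We have
$r=c^2/(1+e\cos\theta)$ and $dt=r^2d\theta/c$.

As in \cite{MS} and \cite{ZL}, we put $q=r(\theta)w$ and take $\theta$ as the independent variable. We do not
need to rotate the axes. With $u=1/r$ one finds
$$ \dot q=c(uw'-u'w),\qquad \ddot q=c^2u^2(uw''-u''w),\qquad c^2(u''+u)=1 . $$
Since $\nabla U(q)=u^2\nabla U(w)$, the system (\ref{1.1}) becomes
\begin{equation}\label{3.1}
w''+w=\frac{\nabla V(w)}{1+e\cos\theta},\qquad V(w)=\frac12\|w\|^2+U(w).
\end{equation}
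The solution (\ref{2.2}) becomes $w_*(\theta)=\cos\theta\,a+\sin\theta\,Ja$. Its squared mutual distances are
positive constants, also for complex $\theta$. So $V$ is holomorphic near this curve, with the principal square
roots, and $\nabla V(w_*(\theta))=0$.

We use the initial values $(b,v)=(w(0),w'(0))$ as coordinates near $x(k,1)$. Thus $q=(1-e)b$ and $p=cv/(1-e)$,
and $x(k,1)$ becomes the point
$$ x_0=(a,Ja). $$
From now on Hamiltonian fields and Poisson brackets of functions of $(b,v)$ are computed with $(b,v)$ in place of
$(q,p)$. This only multiplies them by the constant $c\neq0$.

It is convenient to use the position $\alpha$ of a pole as the parameter in (\ref{3.1}). We therefore consider
\begin{equation}\label{3.2}
w''+w=\rho_\alpha(\theta)\nabla V(w),\qquad \rho_\alpha(\theta)=\frac{\cos\alpha}{\cos\alpha-\cos\theta},
\end{equation}
for $\alpha$ in the connected open set
$$ \cA=\C\setminus\big((-\infty,-\pi]\cup\{0\}\cup[\pi,\infty)\big). $$
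Equation (\ref{3.1}) is the case $\alpha=\pm\alpha(k)$, where $\alpha(k)=\pi-\ii\log k$. For $\alpha\in\cA$,
the function
$$ \tilde\rho_\alpha(\theta)=\rho_\alpha(\theta)-\frac{\cot\alpha}{\theta-\alpha} $$
is holomorphic near the closed segment $[0,\alpha]$. Let $\gamma_\alpha$ be the loop which goes from $0$ along this
segment, turns once counterclockwise about $\alpha$, and returns.

At $\theta=\alpha$ the Kepler radius is infinite. The logarithm in the next proof is the logarithmic term of
Chazy's expansion of hyperbolic motions (\cite{Ch}; see also \cite{DMMY}).

\head{Proposition 3.1}{\it For $(\alpha,b,v)$ in a neighborhood of $\cA\times\{x_0\}$, the solution of (\ref{3.2})
with initial values $(b,v)$ has a limit $w(\alpha)$ along the segment $[0,\alpha]$. The function
$V_\alpha(b,v)=V(w(\alpha))$ is holomorphic in $(\alpha,b,v)$ and has the following properties.

(i) $dV_\alpha(x_0)=0$, and the Taylor coefficients at $x_0$ of the flow $\Psi_\alpha^s$ of $X_{V_\alpha}$ are
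polynomials in $s\in\C$.

(ii) The continuation of solutions along $\gamma_\alpha$ is the germ $\Psi_\alpha^s$ with $s=-2\pi\ii\cot\alpha$.}

\medskip
{\bf Proof.} Put $\ell(\theta)=\cot\alpha\,\log(1-\theta/\alpha)$ with $\ell(0)=0$, and let
$y=w'-\ell\,\nabla V(w)$. Then (\ref{3.2}) becomes
\begin{equation}\label{3.3}
w'=y+\ell\,\nabla V,\qquad y'=-w+\tilde\rho_\alpha\nabla V-\ell\,\nabla^2V\,(y+\ell\,\nabla V).
\end{equation}
This system has the Hamiltonian $\frac12\|y+\ell\nabla V\|^2+\frac12\|w\|^2-\tilde\rho_\alpha V$, and
$(w_*,w_*')$ solves it. Write $\theta=\alpha u$ with $0\le u<1$. Near this solution the right hand side is
holomorphic in $(\alpha,w,y)$. Locally uniformly in $\alpha$, it and its first derivatives in $(w,y)$ are bounded
by a multiple of the integrable function $1+\log^2(1-u)$. By Picard iteration and Gronwall's inequality, the
solutions starting near $x_0$ extend continuously to $u=1$, and they depend holomorphically on $(\alpha,b,v)$,
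uniformly in $u\in[0,1]$. The map $S(b,v)=(w(\alpha),y(\alpha))$ is a locally uniform limit of holomorphic
symplectic maps, so it is symplectic.

The flow of the Hamiltonian $V(w)$ is $F^s(w,y)=(w,y-s\nabla V(w))$, and
$\Psi^s_\alpha=S^{-1}\circ F^s\circ S$. Since $\nabla V(w_*(\alpha))=0$, each $F^s$ fixes $S(x_0)$. This proves (i).

Let $S_\delta$ be the flow of (\ref{3.3}) from $0$ to $(1-\delta)\alpha$. Let $B_\delta$ be its flow once around the
circle $|\theta-\alpha|=\delta|\alpha|$, with $\ell$ continued analytically. Then
$B_\delta={\rm id}+O(\delta\log^2\delta)$ on a fixed neighborhood of $S(x_0)$. After this turn $\ell$ has increased
by $2\pi\ii\cot\alpha$. Returning to the original branch of $\ell$, with $w$ and $w'$ unchanged, adds
$2\pi\ii\cot\alpha\,\nabla V(w)$ to $y$. So the continuation along $\gamma_\alpha$ equals
$$ S_\delta^{-1}\circ F^{-2\pi\ii\cot\alpha}\circ B_\delta\circ S_\delta $$
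for all small $\delta>0$. Letting $\delta\to0$ gives (ii). \hb

Define
\begin{equation}\label{3.4} W_m=(X_{V_\alpha})^mV_{-\alpha},\qquad m\ge1, \end{equation}
and let $\mathfrak w_\alpha$ be the Lie algebra of germs at $x_0$ which the $W_m$ generate under the Poisson bracket.

\head{Theorem 3.2}{\it Let $0<k<1$ and $W\in\mathfrak w_{\alpha(k)}$. For every invariant $T$ on an open set
containing $\cE$ and every $t\in\R$, we have $L_{X_W}T_t=0$ near $x_0$. Moreover
\begin{equation}\label{3.5} X_HW=0,\qquad X_{C_a}W=0\quad(1\le a\le\nu),\qquad ZW=W . \end{equation}}

{\bf Proof.} Write $\alpha=\alpha(k)$, and note that $\cot\alpha\neq0$. Put
$$ G_{s,s'}=\Psi_\alpha^{-s}\circ\Psi_{-\alpha}^{s'}\circ\Psi_\alpha^{s}\circ\Psi_{-\alpha}^{-s'} . $$
If $s,s'\in(2\pi\ii\cot\alpha)\Z$, then $G_{s,s'}$ is the monodromy of a commutator in $\pi_1(\Sigma_k,1)$, by
Proposition 3.1(ii). So it preserves $T_t$, by Theorem 2.3. Write $T_t=A/f$ near $x_0$, with $A$ and $f$
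holomorphic. By Proposition 3.1(i), the Taylor coefficients of
$$ f\cdot G_{s,s'}^*A-(f\circ G_{s,s'})\cdot A $$
are polynomials in $(s,s')$. They vanish on the lattice above, so they vanish identically. Thus
$G_{s,s'}^*T_t=T_t$ for all $s,s'\in\C$.

Differentiating in $s'$ at $0$, we see that the Hamiltonian field of $V_{-\alpha}\circ\Psi_\alpha^s-V_{-\alpha}$
preserves $T_t$. Differentiating $m$ times in $s$ at $0$ gives $L_{X_{W_m}}T_t=0$. Since
$X_{\{f,g\}}=[X_f,X_g]$, the first assertion follows.

Applied to the invariants $H$ and $C_a$, it gives the first two equations in (\ref{3.5}). Applied to $\vartheta$
at $t=0$, it gives $0=L_{X_W}\eta$, which by (\ref{1.4}) means $d(W-ZW)=0$. Brackets of functions with a critical
point at $x_0$ vanish there to second order. So $W$ and $dW$ vanish at $x_0$, and hence $ZW=W$. \hb

We shall estimate the size of $\mathfrak w_\alpha$ at $\alpha=\pi/2$. This is the limit of infinite eccentricity,
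in which the bodies move on straight lines. The computation is the usual first order approximation of scattering
theory (compare \cite{DMMY}). Put
\begin{equation}\label{3.6}
\epsilon=-\cos\alpha,\qquad \chi(b,v)=\sum_{i<j}\frac{\kappa_{ij}}{|v_{ij}|}\log|b_{ij}\wedge v_{ij}|^2,\qquad
D=\<\nabla V(v),\nabla_b\>.
\end{equation}
Then $\epsilon$ is a local coordinate at $\alpha=\pi/2$, and $\chi$ is holomorphic near $x_0$.

\head{Proposition 3.3}{\it Near $(\pi/2,x_0)$ we have $W_m=\epsilon\,D^{m+1}\chi+O(\epsilon^2)$ for all $m\ge1$.}

\medskip
{\bf Proof.} All functions involved are holomorphic, so we may take $(b,v)$ real, and we may differentiate the
expansions. For $\epsilon=0$ the solution is $w_0=b\cos\theta+v\sin\theta$. Hence $w(\pm\alpha)=\pm v+O(\epsilon)$
and $X_{V_\alpha}=D+O(\epsilon)$. Variation of constants in (\ref{3.2}) gives
$$ w(\pm\alpha)=b\cos\alpha\pm v\sin\alpha
+\epsilon\int_0^\alpha\frac{\sin(\alpha-\theta)}{\cos\theta-\cos\alpha}\,\nabla V(w(\pm\theta))\,d\theta . $$
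The kernel equals $\cos\frac{\alpha-\theta}2/\sin\frac{\alpha+\theta}2$, which is $1+O(\epsilon)$ uniformly on the
segment. Add the two formulas, use $\int_{-\pi/2}^{\pi/2}w_0\,d\theta=2b$, and substitute $s=\tan\theta$. Up to
$O(\epsilon^2)$ we obtain
$$ w(\alpha)+w(-\alpha)=\epsilon\int_{-\pi/2}^{\pi/2}\nabla U(w_0)\,d\theta
=\epsilon\int_{-\infty}^\infty\nabla U(b+sv)\,ds=-\epsilon\,\nabla_b\chi . $$
The last step uses, for vectors $B,Y\in\R^d$ with $B^\perp\neq0$ the component of $B$ orthogonal to $Y\ne0$,
$$ \int_{-\infty}^\infty\frac{B+sY}{|B+sY|^3}\,ds=\frac{2B^\perp}{|Y|\,|B^\perp|^2}
=\frac1{|Y|}\nabla_B\log|B\wedge Y|^2 . $$
Since $V$ is even,
$$ V_{-\alpha}-V_\alpha=V(-w(-\alpha))-V(w(\alpha))=\epsilon\,D\chi+O(\epsilon^2). $$
Now apply $(X_{V_\alpha})^m$, which annihilates $V_\alpha$. \hb

\section{The jets of the Lie algebra and the classification of the invariants}

The value of $L_{X_W}T$ at a point depends linearly on the $2$-jet of $W$ at that point. We show that
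$\mathfrak w_\alpha$ has as many $2$-jets as (\ref{3.5}) allows. Studying a flow through the jets of the
transformations which preserve its invariants is the viewpoint of Malgrange's nonlinear Galois theory (cf.
\cite{Ca}), but we use no result of that theory. Put
$$ \mu=2N-\nu-2,\qquad \Lambda=1+\mu+\frac{\mu(\mu+1)}2 . $$

\head{Theorem 4.1}{\it There exist $k\in(0,1)$ and $\Lambda$ elements of $\mathfrak w_{\alpha(k)}$ whose $2$-jets
are linearly independent at all points near $x_0$ outside a proper analytic subset.}

\medskip
We first treat the limit $\alpha=\pi/2$.

\head{Proposition 4.2}{\it Let $\mathfrak w$ be the Lie algebra generated by the functions $D^m\chi$, $m\ge2$.
There are points $x$ arbitrarily close to $x_0$ at which the $2$-jets of the elements of $\mathfrak w$ span a space
of dimension at least $\Lambda$.}

\medskip
{\bf Proof.} {\it Step 1. The choice of $x=(b,v)$.} Write $G=\nabla U(v)$. The analytic function
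$G_{ij}\wedge v_{ij}$ is not identically zero on the connected space of real configurations without collision.
Indeed, it is unbounded when a third point $v_l$ approaches $v_i$ orthogonally to $v_{ij}$. So we can choose a real
$v$ near $Ja$ with $G_{ij}\wedge v_{ij}\neq0$ for all pairs, with no three of the $v_i$ collinear and, if $d=3$, no
four coplanar.

If $d=2$, attach to each pair $\{i,j\}$ one index $\beta$ and a unit vector ${\bf n}_\beta$ orthogonal to $v_{ij}$.
If $d=3$, attach to it two indices $\beta$ and the two vectors ${\bf n}_\beta={\bf n}'\pm\ii{\bf n}''$, where
${\bf n}',{\bf n}''$ is an orthonormal basis of $v_{ij}^\perp$. These vectors are chosen locally analytic in $v$. Put
\begin{equation}\label{4.1}
\lambda_\beta=\lambda_{ij}=\frac{\kappa_{ij}}{|v_{ij}|},\qquad
s_\beta=-\frac{b_{ij}\cdot{\bf n}_\beta}{G_{ij}\cdot{\bf n}_\beta}.
\end{equation}
The function $s_\beta$ depends only on the line $\C{\bf n}_\beta$. It is annihilated by the infinitesimal rotations
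and by $Z=(2b,-v)$. For fixed $v$, the $s_\beta$ are distinct nonzero linear forms in $b$. Choose a real $b$ near
$a$ at which their values are distinct and nonzero.

The operator $D$ is the derivative in $s$ along the line $b+s(v+G)$. The polynomial
$|(b_{ij}+sG_{ij})\wedge v_{ij}|^2$ in $s$ has the two roots $s_\beta$ attached to $\{i,j\}$ if $d=3$, and the
double root $s_\beta$ if $d=2$. Hence
\begin{equation}\label{4.2}
D^m\chi=-(4-d)\,(m-1)!\sum_\beta\lambda_\beta\,s_\beta^{-m}.
\end{equation}

{\it Step 2. Separating the pairs.} Let $\mathfrak l$ be the set of formal power series at $x$ which agree, to
each finite order, with some element of $\mathfrak w$. It is a Lie algebra, and it has the same $2$-jets as
$\mathfrak w$.

By Hermite interpolation, a linear combination of the powers $s^{-m}$, $m\ge2$, can have arbitrary finite jets at
the distinct nonzero points $s_\beta(x)$. So (\ref{4.2}) shows that $\lambda_\beta\,\varphi(s_\beta)\in\mathfrak l$
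for each single index $\beta$ and each polynomial $\varphi$. In particular $\lambda_P\in\mathfrak l$ for each pair $P$.

The functions $u_{\beta,P}=\{\lambda_P,s_\beta\}$ depend only on $v$, and functions of $v$ commute with each other.
Taking successive brackets of $\lambda_\beta\varphi(s_\beta)$ with $\lambda_{P_1},\dots,\lambda_{P_m}$ therefore gives
$$ \lambda_\beta\,u_{\beta,P_1}\cdots u_{\beta,P_m}\,\varphi^{(m)}(s_\beta). $$
It follows that
\begin{equation}\label{4.3}
\lambda_\beta\,f\in\mathfrak l\quad\mbox{for every polynomial $f$ in $s_\beta$ and the $u_{\beta,P}$}.
\end{equation}
Let $E_\beta$ be the complex span of $ds_\beta$ and all $du_{\beta,P}$ at $x$, and let $E=\sum_\beta E_\beta$.

Suppose that $\beta$ is attached to $\{i,j\}$ and that $l\neq i,j$. Then
$v_{il}\cdot{\bf n}_\beta=v_{jl}\cdot{\bf n}_\beta\neq0$ at $x$, and direct differentiation gives
\begin{equation}\label{4.4}
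u_{\beta,ij}=0,\qquad
u_{\beta,il}=\frac{\kappa_{il}}{m_i|v_{il}|^3}\,\frac{v_{il}\cdot{\bf n}_\beta}{G_{ij}\cdot{\bf n}_\beta},\qquad
u_{\beta,jl}=-\frac{\kappa_{jl}}{m_j|v_{jl}|^3}\,\frac{v_{jl}\cdot{\bf n}_\beta}{G_{ij}\cdot{\bf n}_\beta}.
\end{equation}
Taking the logarithmic differential of $u_{\beta,il}/u_{\beta,jl}$, we get
\begin{equation}\label{4.5} d\log\big(|v_{il}|/|v_{jl}|\big)\in E_\beta . \end{equation}

{\it Step 3. We have $\dim E\ge\mu$.} Let the vector $(\delta b,\delta v)$ be annihilated by $E$. By (\ref{4.5}),
all the numbers $\delta\log|v_{ij}|$ are equal. Subtracting a multiple of $Z$, we may assume that they vanish. Points
in general position are infinitesimally rigid when all their mutual distances are fixed, and the center of mass
is fixed. So after subtracting an infinitesimal rotation we have $\delta v=0$.

The equations $\delta s_\beta=0$ now say that $\delta b_{ij}=t_{ij}v_{ij}$ for some numbers $t_{ij}$. Summing around
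a triangle, which is not collinear, gives $t_{ij}=t_{jl}=t_{li}$. Hence $\delta b$ is a multiple of $v$. Thus the
annihilator of $E$ has dimension at most $1+\nu+1$.

\smallskip
{\it Step 4. The quadratic terms.} Let $\mathfrak g$ be the space of quadratic parts of those elements of
$\mathfrak l$ whose value and differential vanish at $x$. It is a Lie algebra of quadratic forms under the Poisson
bracket. By (\ref{4.3}), $\Sym^2E_\beta\subset\mathfrak g$ for each $\beta$.

Suppose that $E',E''$ are spaces of linear forms with $\Sym^2E',\Sym^2E''\subset\mathfrak g$ and $\{E',E''\}\neq0$.
The identity $\{\xi^2,\xi'^2\}=4\{\xi,\xi'\}\,\xi\xi'$ shows that $\xi\xi'\in\mathfrak g$ for a dense set of pairs
$(\xi,\xi')\in E'\times E''$, and hence for all pairs. So $\Sym^2(E'+E'')\subset\mathfrak g$.

Let $\beta$ be attached to $\{i,j\}$ and $\beta'$ to $\{i,l\}$, with $l\ne j$. By (\ref{4.5}), $E_{\beta'}$ contains
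the differential of $\log(|v_{ij}|/|v_{jl}|)$. By (\ref{4.4}),
$$ \big\{\log(|v_{ij}|/|v_{jl}|),\,s_\beta\big\}=u_{\beta,jl}/\lambda_{jl}\neq0\quad\mbox{at }x . $$
Thus $\{E_\beta,E_{\beta'}\}\neq0$ whenever the two pairs share exactly one body. Since $n\ge3$, any two indices are
joined by a chain of such steps. Adding the spaces $E_\beta$ one at a time, we obtain $\Sym^2E\subset\mathfrak g$.

\smallskip
Finally we count jets. The element $\lambda_\beta\in\mathfrak l$ does not vanish at $x$. By (\ref{4.3}), every form
in $E$ is the differential of an element of $\mathfrak l$ which vanishes at $x$. Together with Steps 3 and 4, this
gives at least $1+\mu+\mu(\mu+1)/2$ independent $2$-jets. \hb

{\bf Proof of Theorem 4.1.} Choose $\Lambda$ iterated brackets of the functions $D^{m+1}\chi$, $m\ge1$, whose
$2$-jets are independent at a point $x$ given by Proposition 4.2. Choose a $\Lambda\times\Lambda$ minor of the matrix
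of these jets which is nonzero at $x$. Form the same brackets of the $W_m$, and let $\Delta(\alpha,b,v)$ be the same
minor. It is holomorphic near $\cA\times\{x_0\}$.

By Proposition 3.3, the quotient of $\Delta$ by a suitable power of $\epsilon$ tends to the original minor as
$\alpha\to\pi/2$. So some Taylor coefficient of $\Delta(\alpha,\cdot)$ at $x_0$ is a holomorphic function on $\cA$
which is not identically zero. Since $\cA$ is connected, this function cannot vanish on the whole half line
$\{\alpha(k)\mid0<k<1\}$. \hb

{\bf Proof of Theorem 1.1.} The linear combinations in the theorem are invariants. We prove the converse on
any connected open set $\cO$ with $\cE\subset\cO\subset\cP$. Let $T$ be an invariant on $\cO$, fix $t\in\R$, and
take $k$ from Theorem 4.1.

Let $K_x$ be the complex span of $X_H,X_{C_1},\dots,X_{C_\nu},Z$ at $x$. At a generic point it has dimension
$\nu+2$, because the $q$-components of these fields are $p$, the infinitesimal rotations of $q$, and $2q$. We have
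$\omega(X_H,Z)=2H$, while $X_H$ is $\omega$-orthogonal to the $X_{C_a}$. If $d=3$, then $\{C_1,C_2\}=\pm C_3$. Hence
$\omega$ has rank $\nu+1$ on $K_x$ at a generic point, that is,
\begin{equation}\label{4.6} \dim(K_x\cap K_x^\omega)=1 . \end{equation}
Here $K_x^\omega$ is the symplectic orthogonal of $K_x$.

Let $x$ be a generic complex point near $x_0$. Let $\cS_x$ be the space of $2$-jets at $x$ of the germs satisfying
(\ref{3.5}), and let $K_x^\circ$ be the annihilator of $K_x$, of dimension $\mu$. If a jet in $\cS_x$ has value $0$,
its differential lies in $K_x^\circ$. If the differential vanishes too, then differentiating (\ref{3.5}) shows that
the Hessian lies in $\Sym^2K_x^\circ$. So $\dim\cS_x\le\Lambda$. By Theorems 3.2 and 4.1, equality holds at each
step of this count, and $\cS_x$ is spanned by jets of elements of $\mathfrak w_{\alpha(k)}$. Theorem 3.2 now gives
\begin{equation}\label{4.7}
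(L_{X_f}T_t)(x)=0\quad\mbox{whenever the $2$-jet of $f$ at $x$ lies in $\cS_x$}.
\end{equation}

Suppose first that $T$ is a function. The differentials of the jets in $\cS_x$ fill the annihilator of $X_H$ and the
$X_{C_a}$: they include $K_x^\circ$, and also a form which does not vanish on $Z$. By (\ref{4.7}), $dT_t(x)$ is a
combination of $dH$ and the $dC_a$. By the identity theorem,
$dT_t\wedge dH\wedge dC_1\wedge\dots\wedge dC_\nu=0$ on $\cO$. Thus $X_HT_t=0$ for all $t$, and (\ref{1.2}) gives
$\partial_tT=0$. So $T$ is a classical function.

Now let $T$ have order $l\ge1$. Take in (\ref{4.7}) a function whose $2$-jet is the square of a form in
$K_x^\circ$. Its Hamiltonian field vanishes at $x$, and the linear part of this field generates the transvections
\begin{equation}\label{4.8} \xi\mapsto\xi+s\,\omega(z,\xi)\,z,\qquad s\in\C, \end{equation}
along a vector $z\in K_x^\omega$. Every such $z$ occurs. So $T_t(x)$ is fixed by all these transvections. By
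(\ref{4.6}), Lemma A of the Appendix and (\ref{1.4}), $T_t(x)$ is a linear combination of monomials in $\omega$,
$dH$, the $dC_a$ and $\eta$. We may replace $\eta$ by $\vartheta$.

Among the monomials of order $l$ in (i), choose a maximal family $M_1,\dots,M_h$ which is linearly independent over
the field of real meromorphic functions on $\R\times\cO$. For each $t$, the minors of order $h+1$ of
$(T,M_1,\dots,M_h)$ vanish near $x_0$. So they vanish on $\R\times\cO$. By Cramer's rule, $T=\sum f_jM_j$ with real
meromorphic $f_j$. Since the $M_j$ are independent invariants, (\ref{1.2}) shows that each $f_j$ is an invariant of
order $0$, and hence a classical function. This proves (i).

Suppose finally that $T$ does not depend on $t$, so that $L_{X_H}T=0$. The function $(-H)^{-1/2}$ satisfies
(\ref{3.5}) near $x_0$, so (\ref{4.7}) applies to it. Subtracting a constant multiple of $H$, we obtain a function
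with a critical point at $x$ whose Hessian is a nonzero multiple of $(dH)^2$. Therefore $T(x)$ is also fixed by the
transvections along $X_H$.

Split the tangent space as $Y\oplus Y^\omega$, where $Y$ is the symplectic plane spanned by $X_H$ and $Z$. The
transvections along $X_H$ act only on $Y$, and those along $K_x^\omega$ act only on $Y^\omega$. So $T(x)$ is a sum of
products of fixed tensors on the two summands. Apply Lemma A to $\C X_H\subset Y$ and to
$K_x\cap Y^\omega\subset Y^\omega$. The second subspace lies in the span of $X_H$ and the $X_{C_a}$. The component of
$\omega$ on $Y$ is a multiple of $\eta\wedge dH$. Hence $T(x)$ is a combination of the monomials in (ii). The argument
with Cramer's rule, applied to these monomials, completes the proof. \hb

{\bf Proof of Theorem 1.2.} We may assume $T\neq0$. The components of $T$ lie in a finite Galois extension of the
field $\mathcal K=\C(t,q,p,(|q_{ij}|))$, whose elements are real meromorphic on $\R\times\cP$. The partial derivatives
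extend uniquely to this extension and commute with the Galois group. So the conjugates $T^1=T,T^2,\dots,T^m$ all
satisfy (\ref{1.2}).

Their product in the symmetric algebra over the space of tensors of order $l$ is an invariant of order $lm$ with
components in $\mathcal K$. By Theorem 1.1, its value at a generic point is fixed by the transvections (\ref{4.8}) with
$z\in K_x^\omega$. By unique factorization, each of these one-parameter groups permutes the finitely many lines
$\C T^j_t(x)$. Being connected, it preserves each line, and being unipotent, it acts trivially on it.

Lemma A and Cramer's rule now give $T=\sum f_jM_j$, where the $f_j$ are algebraic solutions of (\ref{1.2}) of order
$0$. The coefficients of their minimal polynomials over $\mathcal K$ are symmetric functions of their conjugates.
They are therefore invariants, and hence classical functions. It follows that
$df_j\wedge dH\wedge dC_1\wedge\dots\wedge dC_\nu=0$, where $d$ is taken in all the variables $(t,q,p)$. By the
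Jacobian criterion, $f_j$ is algebraic over $\C(H,C_1,\dots,C_\nu)$. \hb

\noindent{\bf Remark 4.3.} The proof of Theorem 1.1 uses an invariant only on a connected neighborhood of $\cE$,
which can be taken inside the region $H<0$. The homothetic orbits in $\cE$ play an essential role. On an invariant
open set where the flow is complete, every analytic tensor field is the initial value of a time dependent
invariant. The assumption $n\ge3$ is also needed, as the Laplace vector of the two-body problem shows.

\section{Appendix. Tensors fixed by transvections}

We use the first fundamental theorem for the symplectic group (\cite{We}, Chapter VI): a polynomial function of
several vectors in a complex symplectic space which is invariant under the symplectic group is a polynomial in their
pairwise symplectic products. The reduction to this theorem below is the standard transfer argument of invariant
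theory.

\head{Lemma A.}{\it Let $(Y,\omega)$ be a complex symplectic vector space, and let $K$ be a subspace with
$\dim(K\cap K^\omega)=1$. Suppose that a covariant tensor $T$ on $Y$ is fixed by the transvections (\ref{4.8}) for all
$z\in K^\omega$. Then $T$ is a linear combination of monomials in $\omega$ and the forms $\omega(\xi,\cdot)$,
$\xi\in K$.}

\medskip
{\bf Proof.} Write $K=K_0\oplus\C z_0$, where $z_0$ spans $K\cap K^\omega$. Then $K_0$ is symplectic. We have
$Y=K_0\oplus Y_1$ with $Y_1=K_0^\omega$, and $K^\omega$ is the orthogonal of $z_0$ in $Y_1$. The transvections act
trivially on $K_0$. The forms vanishing on $Y_1$ are the $\omega(\xi,\cdot)$ with $\xi\in K_0$, and the component of
$\omega$ on $Y_1$ differs from $\omega$ by a combination of products of such forms. Expanding $T$ according to this
splitting, we may therefore assume that $Y=Y_1$ and $K=\C z_0$.

The Lie algebra of the stabilizer of $z_0$ in $\Sp(Y)$ consists of the quadratic Hamiltonians with $z_0$ in their
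kernel. It is spanned by the squares $\omega(z,\cdot)^2$ with $z\in K^\omega$. The stabilizer is connected, because
$\Sp(Y)$ is connected and the orbit $Y\setminus\{0\}$ is simply connected. So the stabilizer fixes $T$.

Hence $gz_0\mapsto gT$, $g\in\Sp(Y)$, is a well defined holomorphic equivariant map $z\mapsto T^z$ on
$Y\setminus\{0\}$. Since $\dim Y\ge2$, it extends to $Y$ by Hartogs' theorem. Expand $T^z(\xi_1,\dots,\xi_l)$ into
terms homogeneous in $z$. Each term is an invariant polynomial in $z,\xi_1,\dots,\xi_l$ which is linear in every
$\xi_j$. By the first fundamental theorem, it is a linear combination of products of factors $\omega(z,\xi_j)$ and
$\omega(\xi_i,\xi_j)$ in which every $\xi_j$ occurs once. In particular the terms of degree greater than $l$ in $z$
vanish. Setting $z=z_0$ proves the lemma. \hb

\end{document}
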